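\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newcommand{\1}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}

\title[Isoperimetric inequalities for polyharmonic operators]{The Rayleigh--Faber--Krahn and Saint-Venant inequalities for polyharmonic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 35J40, 49Q10}
\keywords{Polyharmonic operator, lowest eigenvalue, Faber--Krahn inequality, radial symmetry, Hardy inequality}

\begin{document}

\begin{abstract}
For every order $m$ and every dimension $d>2m$ we prove that balls, and only balls, minimize the lowest Dirichlet eigenvalue of $(-\Delta)^m$ among open sets of given volume, up to null sets. The proof uses neither symmetrization of the eigenfunction nor a maximum principle. It rests on an average of second variations. By means of a sharp Hardy inequality we also prove the Saint-Venant inequality for $(-\Delta)^m$, for all orders and in all dimensions.
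\end{abstract}

\maketitle

\section{Introduction}

\subsection{Aims and scope}

Let $\lambda^{(m)}_\Omega$ be the bottom of the spectrum of $(-\Delta)^m$ with Dirichlet boundary conditions on an open set $\Omega\subset\R^d$, $d\geq2$. Frank, Laptev and Suragan \cite{FLS} bound this number from below in terms of a generalized inradius. Their method is designed to avoid the Rayleigh--Faber--Krahn inequality, whose validity for $(-\Delta)^m$ they single out as a major open problem. That problem is the subject of this paper. We prove
\begin{itemize}
\item the Rayleigh--Faber--Krahn inequality for $(-\Delta)^m$, for every $m$ and all $d>2m$,
\item the radial symmetry of ground states of order $2m$ with an arbitrary nonlinearity, in the same range,
\item the Saint-Venant inequality for $(-\Delta)^m$, for every $m$ and all $d\geq2$.
\end{itemize}
The sets need not be bounded, connected or regular. Our main interest is in the case $m\geq3$. We do not settle the eigenvalue problem in dimensions $d\leq2m$. There we obtain the conjectured inequality only up to a factor that is independent of $m$.

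\subsection{Reminder on the Dirichlet Laplacian}

Let $\Omega^*$ be the ball centered at the origin with $|\Omega^*|=|\Omega|$. Faber and Krahn proved Rayleigh's conjecture $\lambda^{(1)}_\Omega\geq\lambda^{(1)}_{\Omega^*}$, and P\'olya proved Saint-Venant's conjecture that $\Omega^*$ has the largest torsional rigidity. Both results follow from the fact that symmetric decreasing rearrangement does not increase the Dirichlet integral. From the first one Lieb \cite{Lieb} deduced that, for all $r>0$,
\begin{equation}\label{eq:lieb}
\lambda^{(1)}_\Omega\geq\frac{\lambda^{(1)}_B}{r^2}\left(\Psi_r^{-2/d}-1\right),
\qquad
\Psi_r:=\sup_{x\in\R^d}\frac{|\Omega\cap B_r(x)|}{|B_r(x)|}\,,
\end{equation}
where $B$ is the unit ball. A second route to symmetry, due to Lopes \cite{Lo} and Mari\c s \cite{Ma}, is to cut a minimizer along a hyperplane and reflect its halves.

For $m\geq2$ neither rearrangement nor reflection preserves the Sobolev space $H^m$, and first eigenfunctions may change sign.

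\subsection{The polyharmonic operator. Previous results}

\subsubsection*{The lowest eigenvalue}
For the clamped plate, $m=2$, the optimality of the ball was shown by Nadirashvili \cite{Na} for $d=2$ and by Ashbaugh and Benguria \cite{AB} for $d=2,3$. Their reduction to a problem on two balls is not sharp for $d\geq4$; see \cite{AL}. Recently Suragan \cite{Su} and Dai, Sun and Zhang \cite{DSZ} treated $d=4,5$ through a comparison with $\lambda_\Omega^{(1)}$. For general $m$, Leylekian \cite{Le} studied the existence of optimal sets. We have found no case with $m\geq3$ in the literature in which the optimal set is identified.

\subsubsection*{The torsional rigidity}
For $m=2$, Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL} showed that the ball maximizes the mean deflection under a uniform load. For variable loads, which correspond to an $L^1$ norm, they proved optimality of the ball for the compliance when $d=2$ and left $d\geq3$ open. Bucur and Laugesen \cite{BuLa} extended the planar result to all Lebesgue exponents and conjectured its analogue for $d\geq3$. On an interval the sharp constant is known for all $m$; see \cite{HNOR}.

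\subsubsection*{Symmetry of ground states}
Lenzmann and Sok \cite{LeSo} proved radial symmetry in problems of any order by a rearrangement in Fourier space. Their method needs the exponent of the nonlinearity to be an even integer.

\section{Main results}

Throughout, $m\geq2$ is an integer and trial functions are real-valued. We put
$$
h[u]:=\int_{\R^d}|\xi|^{2m}|\hat u(\xi)|^2\,d\xi=\int_{\R^d}|\nabla^mu|^2\,dx\,,
$$
where $\nabla^mu$ is the tensor of all derivatives of order $m$. The space $H^m_0(\Omega)$ is the closure of $C^\infty_c(\Omega)$ in $H^m(\R^d)$, and
$$
\lambda^{(m)}_{\Omega,q}:=\inf_{0\neq u\in H^m_0(\Omega)}\frac{h[u]}{\|u\|_q^2}\,.
$$
Thus $\lambda^{(m)}_\Omega=\lambda^{(m)}_{\Omega,2}$. If $d>2m$, we write $2^*:=2d/(d-2m)$.

\subsection{The Rayleigh--Faber--Krahn inequality}

\begin{thm}\label{main}
Let $d>2m$ and let $\Omega\subset\R^d$ be open with $0<|\Omega|<\infty$. Then
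$$
\lambda^{(m)}_\Omega\geq\lambda^{(m)}_{\Omega^*}\,.
$$
More generally, $\lambda^{(m)}_{\Omega,q}\geq\lambda^{(m)}_{\Omega^*,q}$ for all $1\leq q<2^*$. If equality holds for one such $q$, then $\Omega$ is a ball up to a set of measure zero.
\end{thm}

With this theorem, Lieb's argument for \eqref{eq:lieb} becomes available for polyharmonic operators.

\begin{cor}\label{inradius}
Let $d>2m$ and let $\Omega\subset\R^d$ be open and nonempty. Then, for any $r>0$ and with $\Psi_r$ as in \eqref{eq:lieb},
$$
\lambda^{(m)}_\Omega\geq\frac{\lambda^{(m)}_B}{r^{2m}}\left(\Psi_r^{-1/d}-1\right)^{2m}.
$$
The constant $\lambda^{(m)}_B$ cannot be increased.
\end{cor}

Theorem \ref{main} is proved in Section \ref{sec:fk} and Corollary \ref{inradius} in the appendix.

\subsection{Radial symmetry of ground states}

Theorem \ref{main} is deduced from a symmetry result for the higher order version of the minimization problem of Berestycki and Lions \cite{BeLi}.

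\begin{thm}\label{symmetry}
Let $d>2m$ and let $F:\R\to\R$ be a Borel function with $F(0)=0$. Suppose that $u$ minimizes $h$ on the set
$$
\Big\{v\in H^m(\R^d):\ F(v)\in L^1(\R^d),\ \int_{\R^d}F(v)\,dx=1\Big\}\,.
$$
Then $u$ is radially symmetric about some point.
\end{thm}

\begin{remarks}
(a) It is important that $F$ may be discontinuous, since this allows us to include the volume of $\{v\neq0\}$ in the constraint. The proof uses no Euler--Lagrange equation and no regularity of a free boundary.

(b) The theorem also applies to the Gagliardo--Nirenberg inequality that bounds $\|v\|_q$, $2<q<2^*$, in terms of $h[v]$ and $\|v\|_2$. For $d>2m$ all its optimizers are radial, whether or not $q$ is an even integer. See Remark \ref{gn}.
\end{remarks}

Theorem \ref{symmetry} is proved in Section \ref{sec:symm}.

\subsection{The Saint-Venant inequality}

For $q=1$ a different argument removes the restriction on the dimension. Let
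$$
K_{m,d}:=2^m\,m!\;d(d+2)\cdots(d+2m-2)\,.
$$

\begin{thm}\label{sv}
Let $d\geq2$, let $\Omega\subset\R^d$ be open with $0<|\Omega|<\infty$ and let $R$ be the radius of $\Omega^*$. Then
$$
\lambda^{(m)}_{\Omega,1}\geq\lambda^{(m)}_{\Omega^*,1}=K_{m,d}\left(\int_{\Omega^*}(R^2-|x|^2)^m\,dx\right)^{-1}.
$$
If equality holds, then $\Omega$ is a ball up to a set of measure zero. Moreover,
\begin{equation}\label{eq:nonsharp}
\lambda^{(m)}_\Omega\geq K_{m,d}\,R^{-2m}\geq2^{-d/2}\,\lambda^{(m)}_{\Omega^*}\,.
\end{equation}
\end{thm}

\begin{remark}
Let $u\in H^m_0(\Omega)$ solve $(-\Delta)^mu=f$ in $\Omega$, where $|f|\leq1$. Then $\lambda^{(m)}_{\Omega,1}\|u\|_1^2\leq h[u]=\int fu\leq\|u\|_1$, and therefore
$$
\int_\Omega fu\,dx\leq\int_\Omega|u|\,dx\leq1/\lambda^{(m)}_{\Omega^*,1}\,.
$$
Both inequalities are equalities for $\Omega=\Omega^*$ and $f=1$. So the uniformly loaded ball maximizes the compliance, the mean deflection and the total deflection. For $m=2$ this answers questions raised in \cite{ABLL}.
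\end{remark}

Theorem \ref{sv} is proved in Section \ref{sec:sv}.

\section{The technical lemma}\label{sec:lemma}

We write $x=r\omega$ with $\omega\in\Sph^{d-1}$, and $\nabla_\omega$, $\Delta_\omega$ for the gradient and the Laplacian on the sphere. On $\R^d\setminus\{0\}$ consider the vector fields
$$
X_j:=r\,\partial_j-x_j\,\partial_r\,,\qquad j=1,\dots,d\,.
$$
In polar coordinates $X_j$ is the conformal field $\nabla_\omega\omega_j$ and does not involve $r$. Hence its flow $\Phi^j_t$ is complete and satisfies $\Phi^j_t(r\omega)=r\,\Phi^j_t(\omega)$ with $|\Phi_t^j(\omega)|=1$. In particular, it leaves radial functions unchanged. We have
\begin{equation}\label{eq:fields}
\operatorname{div}X_j=-(d-1)\,\omega_j\,,\qquad
\sum_j|X_ju|^2=|\nabla_\omega u|^2\,,\qquad
\sum_jX_j^2=\Delta_\omega\,.
\end{equation}
The third identity follows from the first two by an integration by parts, because $\sum_j\omega_jX_j=0$.

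The idea of summing second variations over the conformal fields of a sphere is due to Lawson and Simons \cite{LaSi} for minimal currents and to Xin \cite{Xin} for harmonic maps. We apply it on all concentric spheres at once. On average, these deformations preserve integrals of functions of $u$ and lower $h[u]$.

\begin{lemma}\label{lemma}
Let $d>2m$.
\begin{enumerate}
\item[(a)] For $f\in L^1(\R^d)$ the functions $N_j(t):=\int f\circ\Phi^j_t\,dx$ are smooth, and
$$
N_j'(0)=(d-1)\int_{\R^d}f(x)\frac{x_j}{|x|}\,dx\,,\qquad\sum_{j=1}^dN_j''(0)=0\,.
$$
\item[(b)] For $u\in H^m(\R^d)$ we have $u\circ\Phi^j_t\in H^m(\R^d)$. The functions $h_j(t):=h[u\circ\Phi^j_t]$ are smooth, and
\begin{equation}\label{eq:key}
\frac12\sum_{j=1}^dh_j''(0)\leq-\frac{m(d-3)}{4^{m-1}}\int_{\R^d}\frac{|\nabla_\omega u|^2}{|x|^{2m}}\,dx\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to smooth functions.}
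Let $\mathcal D:=C^\infty_c(\R^d\setminus\{0\})$. The Jacobian of $\Phi^j_t$ is a smooth function of $(t,\omega)$ alone. A change of variables shows that $N_j$ is smooth and that its derivatives at $0$ are bounded linear functionals of $f\in L^1$. For $f\in\mathcal D$ we have $N_j'(0)=\int X_jf$ and $N_j''(0)=\int X_j^2f$. So (a) follows from \eqref{eq:fields} and density.

The derivatives of $\Phi^j_t$ of order $k$ are homogeneous of degree $1-k$. By the chain rule and a change of variables, for $u\in\mathcal D$,
\begin{equation}\label{eq:pullback}
h[u\circ\Phi^j_t]=\sum_{|\alpha|,|\beta|\leq m}\int_{\R^d}a^j_{\alpha\beta}(t,\omega)\,\frac{\partial^\alpha u}{|x|^{m-|\alpha|}}\,\frac{\partial^\beta u}{|x|^{m-|\beta|}}\,dx
\end{equation}
with $a^j_{\alpha\beta}\in C^\infty(\R\times\Sph^{d-1})$. Since $d>2m$, the space $\mathcal D$ is dense in $H^m(\R^d)$, and the Hardy--Rellich inequalities $\||x|^{-k}v\|_2\leq C\|\nabla^kv\|_2$ hold for $k\leq m$. Thus $u\mapsto u\circ\Phi^j_t$ is bounded on $H^m(\R^d)$, formula \eqref{eq:pullback} extends to this space, and $h_j$ is smooth. Moreover, both sides of \eqref{eq:key} are bounded quadratic forms on $H^m(\R^d)$. We may therefore assume that $u\in\mathcal D$. In that case, by \eqref{eq:fields},
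\begin{equation}\label{eq:second}
\frac12\sum_jh_j''(0)=\sum_jh[X_ju]+\int_{\R^d}(\Delta_\omega u)\,(-\Delta)^mu\,dx\,.
\end{equation}

\emph{Step 2. Separation of variables.}
Put $\nu:=(d-2)/2$ and $\mu_\ell:=\ell(\ell+d-2)$. Let $\Pi_\ell$ be the projection in $L^2(\Sph^{d-1})$ onto the spherical harmonics of degree $\ell$. Norms and inner products without a subscript refer to this space. We use the Mellin transform
$$
\tilde u(\tau,\omega):=\frac1{\sqrt{2\pi}}\int_0^\infty r^{d/2-m-i\tau}\,u(r\omega)\,\frac{dr}r\,,\qquad\tau\in\R\,.
$$
It is an isometry from $L^2(|x|^{-2m}dx)$ to $L^2(\R\times\Sph^{d-1})$ and commutes with each $X_j$. If $Y$ is a spherical harmonic of degree $\ell$, then
$$
-\Delta\big(r^aY(\omega)\big)=\big((\ell+\nu)^2-(a+\nu)^2\big)\,r^{a-2}\,Y(\omega)\,.
$$
We apply this $m$ times, starting from $a=m-d/2+i\tau$, and obtain
\begin{equation}\label{eq:mellin}
h[u]=\sum_{\ell\geq0}\int_\R p_m(\ell+\nu,\tau)\,\|\Pi_\ell\tilde u(\tau,\cdot)\|^2\,d\tau\,,
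\end{equation}
where $p_0:=1$ and
\begin{equation}\label{eq:symbol}
p_n(z,\tau):=\prod_{k=0}^{n-1}\big(z^2-(n-1-2k+i\tau)^2\big)=\prod_{k=0}^{n-1}\big((z+n-1-2k)^2+\tau^2\big)\,.
\end{equation}
The two products agree because the set of numbers $n-1-2k$ is symmetric about $0$. Since $u\in\mathcal D$, the norms $\|\Pi_\ell\tilde u(\tau,\cdot)\|$ decay rapidly in $\ell$ and $\tau$.

Next we compute the action of $X_j$. Let $Y$ be a harmonic polynomial, homogeneous of degree $\ell$, and put $z=\ell+\nu$. On the sphere, $X_jY=\partial_jY-\ell\,\omega_jY$. The polynomial $x_jY-(2z)^{-1}|x|^2\partial_jY$ is harmonic. Hence $X_jY$ has components only in the degrees $\ell\pm1$, and
$$
\Pi_{\ell-1}X_jY=\frac{z+\nu}{2z}\,\partial_jY\,.
$$
We have $\sum_j\|\partial_jY\|^2=(\ell^2+\mu_\ell)\|Y\|^2=2z\ell\,\|Y\|^2$ and $\sum_j\|X_jY\|^2=\mu_\ell\|Y\|^2$. Since $\mu_\ell=\ell(z+\nu)$, this gives
$$
\sum_j\|\Pi_{\ell\pm1}X_jY\|^2=\mu_\ell\,\frac{z\mp\nu}{2z}\,\|Y\|^2\,.
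$$
The degrees $\ell$ and $\ell+2$ both contribute to the degree $\ell+1$, but their cross terms disappear in the sum over $j$. Indeed, if $Y'$ is harmonic and homogeneous of degree $\ell+2$, then
$$
\sum_j\langle X_jY,\partial_jY'\rangle=-\ell\sum_j\langle Y,\omega_j\partial_jY'\rangle=-\ell(\ell+2)\langle Y,Y'\rangle=0\,.
$$
We now apply \eqref{eq:mellin} to each $X_ju$ and insert the result in \eqref{eq:second}. This yields
\begin{equation}\label{eq:diagonal}
\frac12\sum_jh_j''(0)=\sum_{\ell\geq1}\mu_\ell\int_\R(Tp_m)(\ell+\nu,\tau)\,\|\Pi_\ell\tilde u(\tau,\cdot)\|^2\,d\tau\,,
\end{equation}
where $T$ acts in the variable $z$ by
$$
(Tp)(z):=\frac{(z-\nu)\,p(z+1)+(z+\nu)\,p(z-1)}{2z}-p(z)\,.
$$

\emph{Step 3. The sign of $Tp_m$.}
We expand $p_m$ in the polynomials
$$
g_0:=1\,,\qquad g_k(z):=\prod_{n=1}^k\big(z^2-(n-\tfrac12)^2\big)\,.
$$
(These are the symbols of the conformally covariant operators on the sphere \cite{Br}, although we do not use this fact.) Shifting the factors in the products, we see that for $k\geq1$
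\begin{equation}\label{eq:shift}
\begin{split}
g_k(z\pm1)&=\big((z\pm k)^2-\tfrac14\big)\,g_{k-1}(z)\,,\\
p_k(z\pm1,\tau)&=\big((z\pm k)^2+\tau^2\big)\,p_{k-1}(z,\tau)\,.
\end{split}
\end{equation}
Thus the operator $(Dp)(z):=(p(z+1)-p(z-1))/(4z)$ satisfies $Dg_k=kg_{k-1}$ and $Dp_k=kp_{k-1}$. As an even polynomial in $z$ of degree $2m$, the function $p_m$ is a linear combination of $g_0,\dots,g_m$. To find the coefficients we apply $D^k$ and evaluate at $z=1/2$, where $g_n$ vanishes for all $n\geq1$. The result is
$$
p_m(z,\tau)=\sum_{k=0}^m\binom mk\,p_{m-k}(\tfrac12,\tau)\,g_k(z)\,.
$$
Clearly $Tg_0=0$. For $k\geq1$ we obtain from \eqref{eq:shift}
\begin{align*}
Tg_k&=\Big(z^2+k^2-\tfrac14-2k\nu-\big(z^2-(k-\tfrac12)^2\big)\Big)\,g_{k-1}\\
&=-k\,(d-1-2k)\,g_{k-1}\,.
\end{align*}
Consequently,
\begin{equation}\label{eq:Tp}
(Tp_m)(z,\tau)=-\sum_{k=1}^m\binom mk\,k\,(d-1-2k)\,p_{m-k}(\tfrac12,\tau)\,g_{k-1}(z)\,.
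\end{equation}
Here $d-1-2k\geq0$ because $d\geq2m+1$. Further, $p_n(\frac12,\tau)\geq4^{-n}$ by \eqref{eq:symbol}, and $g_{k-1}(z)>0$ for $z\geq\nu\geq m-\frac12$. We keep only the term $k=1$ and find
$$
(Tp_m)(\ell+\nu,\tau)\leq-m\,(d-3)\,4^{1-m}\,.
$$
Together with \eqref{eq:diagonal} and the isometry property of the Mellin transform, this proves \eqref{eq:key}.
\end{proof}

\begin{remark}
If $d\leq2m$, the term $k=m$ in \eqref{eq:Tp} has the opposite sign, and it dominates for large $\ell$. So the condition $d>2m$ cannot be removed from the lemma.
\end{remark}

\section{Proof of radial symmetry}\label{sec:symm}

The center of the spheres in Lemma \ref{lemma} is at our disposal. As in Hersch's center of mass argument \cite{He}, we choose it so that the first variations vanish.

\begin{proof}[Proof of Theorem \ref{symmetry}]
Let $f:=F(u)$ and
$$
\Lambda(y):=\int_{\R^d}f(x)\,\big(|x-y|-|x|\big)\,dx\,,\qquad y\in\R^d\,.
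$$
By dominated convergence, $\Lambda$ is differentiable and $\Lambda(y)/|y|\to\int f=1$ as $|y|\to\infty$. Thus $\Lambda$ has a minimum. We take a minimum point as the new origin, so that $\int f(x)\,x/|x|\,dx=0$. By Lemma \ref{lemma}(a), the functions $N_j(t)=\int F(u\circ\Phi^j_t)\,dx$ satisfy
$$
N_j(0)=1\,,\qquad N_j'(0)=0\,,\qquad\sum_jN_j''(0)=0\,.
$$

Put $\theta:=(d-2m)/d$. If $v\in H^m(\R^d)$, $F(v)\in L^1$ and $\int F(v)>0$, then a dilate of $v$ satisfies the constraint. Hence $h[v]\geq h[u]\,(\int F(v))^\theta$. It follows that $h_j(t)-h[u]\,N_j(t)^\theta$ has a local minimum at $t=0$, and so
$$
\sum_jh_j''(0)\geq\theta\,h[u]\sum_jN_j''(0)=0\,.
$$
Since $d\geq5$, the constant in \eqref{eq:key} is not zero. Therefore $\nabla_\omega u=0$ almost everywhere, and $u$ is radial.
\end{proof}

\section{Proof of the Rayleigh--Faber--Krahn inequality}\label{sec:fk}

In this section $d>2m$ and $1\leq q<2^*$. We put $V(u):=|\{u\neq0\}|$, $\gamma:=2/q-2/2^*>0$ and
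\begin{equation}\label{eq:S}
S:=\inf\left\{\frac{h[u]\,V(u)^\gamma}{\|u\|_q^2}:\ u\in H^m(\R^d),\ 0<V(u)<\infty\right\}.
\end{equation}
The quotient is invariant under translations, dilations and multiplication by constants. By the inequalities of H\"older and Sobolev, $S>0$. We show that an optimizer exists, that it is radial, and that it lives on a ball.

The first step is a concentration-compactness argument in the manner of \cite{Lieb,Lions}; compare also \cite{Le}.

\begin{prop}\label{existence}
The infimum \eqref{eq:S} is attained.
\end{prop}

\begin{proof}
Choose $u_n$ with $V(u_n)=\|u_n\|_q=1$ and $h[u_n]\to S$. Since $\|u_n\|_2\leq\|u_n\|_{2^*}$, the sequence is bounded in $H^m(\R^d)$. Fix $s$ with $\max\{2,q\}<s<2^*$. Summing the Sobolev inequality over a tiling by unit cubes $Q$, we get
$$
1\leq\|u_n\|_s^s\leq C\,\|u_n\|_{H^m}^2\,\sup_Q\|u_n\|_{L^s(Q)}^{s-2}\,.
$$
After translations and passing to a subsequence, Rellich's theorem gives $u\neq0$ such that $u_n\to u$ weakly in $H^m$, strongly in $H^{m-1}_{\rm loc}$ and $L^q_{\rm loc}$, and almost everywhere. By lower semicontinuity and Fatou's lemma, the numbers
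$$
a:=\|u\|_q^q\,,\qquad b:=V(u)\,,\qquad e:=h[u]/S
$$
lie in $(0,1]$. The definition of $S$ gives $a^{2/q}\leq e\,b^\gamma$.

For $L\geq1$ let $\eta_L:\R^d\to[0,1]$ be smooth, equal to $0$ on $B_L$ and to $1$ outside $B_{L+1}$, with derivatives bounded uniformly in $L$. Then
\begin{align*}
\liminf_n\|\eta_Lu_n\|_q^q&\geq1-a\,,\\
\limsup_nV(\eta_Lu_n)&\leq1-|\{u\neq0\}\cap B_L|\,,\\
\limsup_nh[\eta_Lu_n]^{1/2}&\leq\Big(S-\int_{B_L}|\nabla^mu|^2\,dx\Big)^{1/2}+C\,\|u\|_{H^{m-1}(B_{L+1}\setminus B_L)}\,.
\end{align*}
We apply the definition of $S$ to $\eta_Lu_n$, let $n\to\infty$ and then $L\to\infty$. This gives $(1-a)^{2/q}\leq(1-e)(1-b)^\gamma$.

Let $t:=(e+\gamma b)/(1+\gamma)\in(0,1]$ and $\kappa:=q(1+\gamma)/2=1+mq/d$. The inequality between the geometric and the arithmetic mean yields $a\leq t^\kappa$ and $1-a\leq(1-t)^\kappa$. Since $\kappa>1$, this forces $t=1$. Hence $a=b=e=1$, and $u$ is an optimizer.
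\end{proof}

\begin{prop}\label{radial}
Every optimizer of \eqref{eq:S} is radial about some point.
\end{prop}

\begin{proof}
Normalize the optimizer $u$ by $V(u)=\|u\|_q=1$, so that $h[u]=S$. With $p:=2^*/q>1$, let
$$
F(z):=p\,|z|^q-(p-1)\,\1_{\{z\neq0\}}\,.
$$
Then $\int F(u)=1$. Let $v\in H^m(\R^d)$ satisfy $F(v)\in L^1$ and $\int F(v)=1$. Since $|F(z)|$ is bounded away from zero for small $z\neq0$, we have $0<V(v)<\infty$. By the definition of $S$ and Young's inequality,
$$
\big(h[v]/S\big)^{2^*/2}\geq\big(\|v\|_q^q\big)^p\,V(v)^{1-p}\geq p\,\|v\|_q^q-(p-1)\,V(v)=1\,.
$$
So $h[v]\geq h[u]$, and Theorem \ref{symmetry} applies.
\end{proof}

\begin{remark}\label{gn}
For $2<q<2^*$ the Gagliardo--Nirenberg inequality can be written as $h[v]^{2^*/2}\geq c\,(\|v\|_q^q)^p(\|v\|_2^2)^{1-p}$ with $p=(2^*-2)/(q-2)>1$. The same proof, with $F(z)=p|z|^q-(p-1)z^2$, shows that its optimizers are radial.
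\end{remark}

A radial optimizer could still be supported in a union of annuli. The next result excludes this.

\begin{prop}\label{annuli}
Let $u\in H^m(\R^d)$ be radial with $V(u)=|B_R|$, where $0<R<\infty$. Then there is $u^\sharp\in H^m_0(B_R)$ with $\|u^\sharp\|_q\geq\|u\|_q$ and $h[u^\sharp]\leq h[u]$. The last inequality is strict unless $\{u\neq0\}=B_R$ up to a set of measure zero.
\end{prop}

\begin{proof}
Write $u(x)=w(s)$ with $s=|x|^2$, and recall that $\nu=(d-2)/2$. On radial functions,
\begin{equation}\label{eq:radialop}
\Delta^m=4^m\,s^{-\nu}\,\partial_s^m\,s^{m+\nu}\,\partial_s^m\,,
\end{equation}
since both differential operators map $s^a$ to $4^m\prod_{k=0}^{m-1}(a-k)(a+\nu-k)\,s^{a-m}$ for every $a$. For $w\in C^\infty_c([0,\infty))$, integration by parts gives
\begin{equation}\label{eq:radialform}
h[u]=2^{2m-1}|\Sph^{d-1}|\int_0^\infty|w^{(m)}(s)|^2\,s^{m+\nu}\,ds\,.
\end{equation}
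By density this holds for all radial $u\in H^m(\R^d)$, and then $w\in H^m_{\rm loc}(0,\infty)\subset C^{m-1}(0,\infty)$.

Let $O$ be the open set of all $s>0$ at which $w,w',\dots,w^{(m-1)}$ do not vanish simultaneously. The derivative of a Sobolev function vanishes almost everywhere on its zero set, so $O$ differs from $\{w\neq0\}$ by a null set. Define $\vartheta(s)\in[0,s]$ by
$$
\int_0^{\vartheta(s)}\sigma^\nu\,d\sigma=\int_{O\cap(0,s)}\sigma^\nu\,d\sigma\,.
$$
On $O$ the function $\vartheta$ is smooth and injective, with $\vartheta'=(s/\vartheta)^\nu\geq1$. It maps $O$ onto a subset of full measure of $(0,R^2)$ and preserves the measure $s^\nu ds$. Define $g\geq0$ almost everywhere on $(0,R^2)$ by
$$
g(\vartheta(s))\,\vartheta'(s)=|w^{(m)}(s)|\qquad\text{for}\ s\in O\,.
$$
Then
\begin{equation}\label{eq:compress}
\int_0^{R^2}g(\sigma)^2\,\sigma^{m+\nu}\,d\sigma=\int_O|w^{(m)}(s)|^2\left(\frac{\vartheta(s)}s\right)^{m+2\nu}s^{m+\nu}\,ds\,.
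\end{equation}
For $x\in B_R\setminus\{0\}$ we put $u^\sharp(x):=w^\sharp(|x|^2)$, where
$$
w^\sharp(s):=\frac1{(m-1)!}\int_s^{R^2}(\sigma-s)^{m-1}g(\sigma)\,d\sigma\,.
$$
Approximate $g$ in $L^2(\sigma^{m+\nu}d\sigma)$ by functions in $C_c^\infty(0,R^2)$. The corresponding functions on $B_R$ belong to $C^\infty_c(B_R)$, converge pointwise to $u^\sharp$ away from the origin and, by \eqref{eq:radialform}, form a Cauchy sequence in $H^m_0(B_R)$. Hence $u^\sharp\in H^m_0(B_R)$, and $h[u^\sharp]\leq h[u]$ by \eqref{eq:compress}.

Let $(\alpha,\beta)$ be a component of $O$. Then $\beta<\infty$, and $w,\dots,w^{(m-1)}$ vanish at $\beta$. For $\alpha<s<\sigma<\beta$ we have $\sigma-s\leq\vartheta(\sigma)-\vartheta(s)$. So Taylor's formula gives
\begin{equation}\label{eq:taylor}
|w(s)|\leq\frac1{(m-1)!}\int_s^\beta(\sigma-s)^{m-1}|w^{(m)}(\sigma)|\,d\sigma\leq w^\sharp(\vartheta(s))\,.
\end{equation}
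Since $\vartheta$ preserves $s^\nu ds$, we obtain $\|u\|_q\leq\|u^\sharp\|_q$.

Finally, suppose that $h[u^\sharp]=h[u]$. By \eqref{eq:taylor}, $w^{(m)}\neq0$ on a subset of positive measure of each component of $O$. By \eqref{eq:compress}, each component therefore contains a point $s$ with $\vartheta(s)=s$, which means that $O$ has full measure in $(0,s)$. Hence $O=(0,R^2)$ up to a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Functions in $H^m_0(\Omega)$ vanish almost everywhere outside $\Omega$, so $\lambda^{(m)}_{\Omega,q}\geq S\,|\Omega|^{-\gamma}$. By Propositions \ref{existence} and \ref{radial}, the problem \eqref{eq:S} has a radial optimizer $u$. Proposition \ref{annuli} gives a ball $B_R$ with
$$
\lambda^{(m)}_{B_R,q}\leq\frac{h[u^\sharp]}{\|u^\sharp\|_q^2}\leq\frac{h[u]}{\|u\|_q^2}=S\,|B_R|^{-\gamma}\,.
$$
By scaling, $\lambda^{(m)}_{\Omega^*,q}=S\,|\Omega|^{-\gamma}$. This proves the inequality.

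Now assume that equality holds. The embedding $H^m_0(\Omega)\subset L^q(\Omega)$ is compact, by Rellich's theorem and the bound $\|v\|_{L^q(\Omega\setminus B_L)}\leq|\Omega\setminus B_L|^{\gamma/2}\|v\|_{2^*}$. So $\lambda^{(m)}_{\Omega,q}$ is attained by some $u$. This function is an optimizer of \eqref{eq:S} with $V(u)=|\Omega|$. After a translation it is radial, and its optimality forces $h[u^\sharp]=h[u]$. By Proposition \ref{annuli}, the set $\{u\neq0\}$ is a ball up to a null set, and hence so is $\Omega$.
\end{proof}

\section{Proof of the Saint-Venant inequality}\label{sec:sv}

In this section $d\geq2$ is arbitrary, and $\Omega$ and $R$ are as in Theorem \ref{sv}. For $x\in\Omega$ and $\omega\in\Sph^{d-1}$ let
$$
\rho_\omega(x):=\inf\{t>0:\ x+t\omega\notin\Omega\}\,,\qquad W_\omega(x):=\rho_\omega(x)\,\rho_{-\omega}(x)\,,
$$
and
$$
W(x):=|\Sph^{d-1}|^{-1}\int_{\Sph^{d-1}}W_\omega(x)\,d\omega\,.
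$$
For $\Omega=\Omega^*$ the intersecting chords theorem gives $W_\omega(x)=R^2-|x|^2$ for every $\omega$. In general, polar coordinates around $x$ show that the mean of $\rho_\omega(x)^d$ over $\omega$ is at most $R^d$. By H\"older's inequality, $0<W\leq R^2$.

By a \emph{chord} we mean a component of the intersection of $\Omega$ with a line. For each direction, almost every line carries only bounded chords.

Like Davies \cite{Da} and Owen \cite{Ow}, we average a one-dimensional Hardy inequality over lines. Their weight, which is the one used in \cite{FLS}, involves $\min\{\rho_\omega,\rho_{-\omega}\}$. We use the product instead, and the resulting inequality is attained on balls.

\begin{prop}\label{hardy}
For all $u\in H^m_0(\Omega)$,
$$
h[u]\geq\frac{K_{m,d}}{|\Sph^{d-1}|}\int_\Omega\int_{\Sph^{d-1}}\frac{u(x)^2}{W_\omega(x)^m}\,d\omega\,dx\geq K_{m,d}\int_\Omega\frac{u^2}{W^m}\,dx\,.
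$$
\end{prop}

\begin{proof}
We claim that for $v\in C^\infty_c(a,b)$
\begin{equation}\label{eq:oned}
\int_a^b|v^{(m)}|^2\,dt\geq(2m)!\int_a^b\frac{v^2}{(t-a)^m(b-t)^m}\,dt\,.
\end{equation}
This expresses a classical property of Gegenbauer polynomials, and we recall the argument. We may assume that $(a,b)=(-1,1)$ and, by approximation, consider $v=(1-t^2)^m\varphi$ with a polynomial $\varphi$. The operator
$$
L\varphi:=(-1)^m\big((1-t^2)^m\varphi\big)^{(2m)}
$$
is symmetric on polynomials with respect to $(1-t^2)^mdt$, and its quadratic form is $\int|v^{(m)}|^2$. It maps $t^n$ to $\frac{(n+2m)!}{n!}\,t^n$ plus terms of lower degree. So its eigenvalues on the polynomials of any bounded degree are at least $(2m)!$. This is \eqref{eq:oned}.

For $u\in C^\infty_c(\Omega)$ we apply \eqref{eq:oned} on the chords in direction $\omega$ and get
$$
\int_\Omega|(\omega\cdot\nabla)^mu|^2\,dx\geq(2m)!\int_\Omega\frac{u^2}{W_\omega^m}\,dx\,.
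$$
The mean of $(\omega\cdot\xi)^{2m}$ over the sphere is
$$
\frac{1\cdot3\cdots(2m-1)}{d(d+2)\cdots(d+2m-2)}\,|\xi|^{2m}=\frac{(2m)!}{K_{m,d}}\,|\xi|^{2m}\,.
$$
Averaging over $\omega$ gives the first inequality, which extends to $H^m_0(\Omega)$ by Fatou's lemma. The second one is Jensen's inequality.
\end{proof}

Next we show that the weight $W$ is most concentrated when $\Omega$ is a ball.

\begin{prop}\label{majorization}
For every measurable set $A\subset\Omega$,
\begin{equation}\label{eq:major}
\int_AW\,dx\leq\int_{A^*}(R^2-|x|^2)\,dx\,.
\end{equation}
Consequently, $\int_\Omega W^m\,dx\leq\int_{\Omega^*}(R^2-|x|^2)^m\,dx$.
\end{prop}

\begin{proof}
Let $a:=|A|$ and $E:=\Omega\setminus A$. We shall bound the left side of \eqref{eq:major} by a function of $a$ and $|\Omega|$, with equality in every step when $A$ and $\Omega$ are concentric balls. This implies \eqref{eq:major}.

\emph{Step 1.} Identify a bounded chord in direction $\omega$ with $I=(-c,c)$, so that $W_\omega=c^2-t^2$ on it. Since $\int_{|t|<|t'|<c}|t-t'|\,dt'=c^2-t^2$, every measurable $J\subset I$ satisfies
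$$
\iint_{J\times J}|t-t'|\,dt\,dt'=2\int_J\int_{J\cap\{|t'|>|t|\}}|t-t'|\,dt'\,dt\leq2\int_J(c^2-t^2)\,dt\,.
$$
Equality holds for $J=\{c'\leq|t|<c\}$, and in particular for $J=I$. We subtract the inequality for $J=E\cap I$ from the equality for $J=I$ and find
$$
2\int_{A\cap I}W_\omega\,dt\leq\iint_{I^2\setminus(E\cap I)^2}|t-t'|\,dt\,dt'\,.
$$
We sum over the chords of a line, which omits only nonnegative contributions of pairs in different chords, and integrate over all parallel lines. Then
$$
2\int_AW_\omega\,dx\leq\int_{\R^d}\int_\R\1_{\Omega^2\setminus E^2}(x,x+t\omega)\,|t|\,dt\,dx\,.
$$
Averaging over $\omega$, we arrive at
\begin{equation}\label{eq:coulomb}
\int_AW\,dx\leq\frac1{|\Sph^{d-1}|}\iint_{\Omega^2\setminus E^2}\frac{dx\,dy}{|x-y|^{d-2}}\,,
\end{equation}
with equality for concentric balls. For $d=2$ the right side equals $(|\Omega|^2-(|\Omega|-a)^2)/(2\pi)$, and \eqref{eq:major} follows.

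\emph{Step 2.} Let $d\geq3$. The right side of \eqref{eq:coulomb} is $(d-2)(\mathcal I(\Omega)-\mathcal I(E))$ with the Coulomb energy
\begin{align*}
\mathcal I(E)&:=\frac1{(d-2)|\Sph^{d-1}|}\iint_{E^2}\frac{dx\,dy}{|x-y|^{d-2}}\\
&\phantom{:}=\sup_{\psi\in\dot H^1(\R^d)}\Big(2\int_E\psi\,dx-\int_{\R^d}|\nabla\psi|^2\,dx\Big)\,.
\end{align*}
Let $\varphi\in\dot H^1(\R^d)$ solve $-\Delta\varphi=\1_\Omega$. It is positive, continuous and vanishes at infinity. For $0<t<M:=\max\varphi$ put
$$
n(t):=|\{\varphi>t\}|\,,\qquad b(t):=|\Omega\cap\{\varphi>t\}|\,.
$$
For a bounded Borel function $\zeta$ let $Z(t):=\int_0^t\zeta$. Testing the equation with $Z(\varphi)$ gives
\begin{equation}\label{eq:test}
\int_{\R^d}\zeta(\varphi)\,|\nabla\varphi|^2\,dx=\int_0^M\zeta(t)\,b(t)\,dt\,.
\end{equation}
In particular, $b(t)=-\frac d{dt}\int_{\{\varphi>t\}}|\nabla\varphi|^2$ for almost every $t$. As in Talenti's work \cite{Ta}, the coarea formula, the isoperimetric inequality and the Schwarz inequality now imply
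\begin{equation}\label{eq:talenti}
d^2|B|^{2/d}\,n(t)^{2-2/d}\leq-n'(t)\,b(t)\qquad\text{for a.e.}\ t\in(0,M)\,.
\end{equation}
Since $b$ is monotone, this also shows that $b>0$ on $(0,M)$.

Choose $\zeta:=\min\{1,a/b\}$ and $\psi:=\varphi-Z(\varphi)$. Then $\psi\leq\int_0^M(1-\zeta)\,dt$. Using $\int_\Omega\psi=\int\nabla\varphi\cdot\nabla\psi$, and \eqref{eq:test} with $\zeta^2$ in place of $\zeta$, we obtain
\begin{align*}
\mathcal I(\Omega)-\mathcal I(E)&\leq\int_{\R^d}|\nabla(\varphi-\psi)|^2\,dx+2\int_A\psi\,dx\\
&\leq\int_0^M\big(\zeta^2b+2a(1-\zeta)\big)\,dt=\int_0^M\frac{\Theta(b(t))}{b(t)}\,dt\,,
\end{align*}
where $\Theta(b):=b^2-(b-a)_+^2$. The function $\Theta$ is nondecreasing, and $b\leq\min\{n,|\Omega|\}$. By \eqref{eq:talenti} and the monotonicity of $n$,
$$
\mathcal I(\Omega)-\mathcal I(E)\leq\frac1{d^2|B|^{2/d}}\int_0^\infty\Theta\big(\min\{s,|\Omega|\}\big)\,s^{2/d-2}\,ds\,.
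$$
For concentric balls, \eqref{eq:talenti} is an equality and $\psi$ is the potential of the shell $E$, which equals its maximum on $A$. So equality holds throughout, and \eqref{eq:major} is proved.

\emph{Step 3.} For $c>0$, the choice $A=\{W>c\}$ in \eqref{eq:major} gives
$$
\int_\Omega(W-c)_+\,dx\leq\int_{\Omega^*}(R^2-|x|^2-c)_+\,dx\,.
$$
We multiply by $m(m-1)c^{m-2}$ and integrate over $c$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sv}]
Let $U(x):=(R^2-|x|^2)_+^m$. By the Schwarz inequality and Propositions \ref{hardy} and \ref{majorization}, every $u\in H^m_0(\Omega)$ satisfies
\begin{equation}\label{eq:chain}
\|u\|_1^2\leq\int_\Omega\frac{u^2}{W^m}\,dx\int_\Omega W^m\,dx\leq K_{m,d}^{-1}\,h[u]\,\|U\|_1\,.
\end{equation}
The function $U$ belongs to $H^m_0(\Omega^*)$. Formula \eqref{eq:radialop}, which holds in every dimension, gives $(-\Delta)^mU=K_{m,d}$ in $\Omega^*$. Hence $h[U]=K_{m,d}\|U\|_1$, and $U$ gives equality in \eqref{eq:chain} for $\Omega=\Omega^*$. This proves the first assertion.

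The first inequality in \eqref{eq:nonsharp} follows from Proposition \ref{hardy} and $W\leq R^2$. For the second one we use $U$ as a trial function:
\begin{align*}
\lambda^{(m)}_{\Omega^*}\leq\frac{K_{m,d}\|U\|_1}{\|U\|_2^2}
&=\frac{K_{m,d}}{R^{2m}}\prod_{k=m+1}^{2m}\Big(1+\frac d{2k}\Big)\\
&\leq\frac{K_{m,d}}{R^{2m}}\prod_{k=m+1}^{2m}\Big(1+\frac1k\Big)^{d/2}\leq2^{d/2}\,\frac{K_{m,d}}{R^{2m}}\,.
\end{align*}

Finally, assume that $\lambda^{(m)}_{\Omega,1}=\lambda^{(m)}_{\Omega^*,1}$. Since $|\Omega|<\infty$, the embedding $H^m_0(\Omega)\subset L^1(\Omega)$ is compact, so some $u\neq0$ gives equality in \eqref{eq:chain}. Then $|u|$ is a multiple of $W^m$, and thus $u\neq0$ almost everywhere in $\Omega$. Equality in Jensen's inequality forces $W_\omega(x)=W(x)$ for almost every $(x,\omega)$. Therefore $(\omega\cdot\nabla)^2W=-2$ in $\Omega$, in the sense of distributions, for almost every $\omega$.

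It follows that $W=r_i^2-|x-x_i|^2$ almost everywhere on each component $\Omega_i$ of $\Omega$, and $\Omega_i\subset B_{r_i}(x_i)$ because $W>0$. Now $W_\omega$ vanishes at the ends of each bounded chord. So for almost every $(x,\omega)\in\Omega_i\times\Sph^{d-1}$ the chord through $x$ in direction $\omega$ is a full chord of $B_{r_i}(x_i)$. Polar coordinates around a suitable point $x$ give $|\Omega_i|=|B_{r_i}|$, and hence $\sum_ir_i^d=R^d$. Equality in \eqref{eq:chain} also requires $\int_\Omega W^m=\|U\|_1$, that is, $\sum_ir_i^{d+2m}=R^{d+2m}$. Thus there is only one component, and the proof is complete.
\end{proof}

\appendix

\section{A bound in terms of the generalized inradius}

We adapt Lieb's averaging over translations \cite{Lieb}.

\begin{proof}[Proof of Corollary \ref{inradius}]
Let $u\in C^\infty_c(\Omega)$ and $v\in C^\infty_c(B_r(0))$ with $\|u\|_2=\|v\|_2=1$, and put $w_y:=u\,v(\cdot-y)$ for $y\in\R^d$. Since $w_y\in C_c^\infty(\Omega\cap B_r(y))$, Theorem \ref{main} gives
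$$
h[w_y]\geq\lambda^{(m)}_B\,r^{-2m}\,\Psi_r^{-2m/d}\,\|w_y\|_2^2\,.
$$
We have $\int\|w_y\|_2^2\,dy=1$. By Plancherel's theorem and Minkowski's inequality,
\begin{align*}
\int_{\R^d}h[w_y]\,dy&=\iint|\xi+\eta|^{2m}\,|\hat u(\xi)|^2\,|\hat v(\eta)|^2\,d\xi\,d\eta\\
&\leq\Big(h[u]^{\frac1{2m}}+h[v]^{\frac1{2m}}\Big)^{2m}.
\end{align*}
Taking the infimum over $u$ and $v$, we obtain
$$
\big(\lambda^{(m)}_B\big)^{\frac1{2m}}\,r^{-1}\,\Psi_r^{-1/d}\leq\big(\lambda^{(m)}_\Omega\big)^{\frac1{2m}}+\big(\lambda^{(m)}_B\big)^{\frac1{2m}}\,r^{-1}\,,
$$
which is the claimed bound. For $\Omega=B$ and $r>1$ we have $\Psi_r=r^{-d}$, and the lower bound tends to $\lambda^{(m)}_B$ as $r\to\infty$. So the constant is optimal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M. S. Ashbaugh and R. D. Benguria, \emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions}, Duke Math. J. \textbf{78} (1995), 1--17.

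\bibitem{ABLL} M. S. Ashbaugh, D. Bucur, R. S. Laugesen and R. Leylekian, \emph{Fourth order Saint-Venant inequalities: maximizing compliance and mean deflection among clamped plates}, arXiv:2501.15026.

\bibitem{AL} M. S. Ashbaugh and R. S. Laugesen, \emph{Fundamental tones and buckling loads of clamped plates}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{23} (1996), 383--402.

\bibitem{BeLi} H. Berestycki and P.-L. Lions, \emph{Nonlinear scalar field equations. I. Existence of a ground state}, Arch. Rational Mech. Anal. \textbf{82} (1983), 313--345.

\bibitem{Br} T. P. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. \textbf{347} (1995), 3671--3742.

\bibitem{BuLa} D. Bucur and R. S. Laugesen, \emph{Rayleigh's conjecture for vibrating plates: simpler planar proof and nonlinear extensions}, arXiv:2610.29840.

\bibitem{DSZ} G. Dai, Y. Sun and Y. Zhang, \emph{Rayleigh's conjecture for clamped plates in dimensions four and five}, arXiv:2611.29957.

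\bibitem{Da} E. B. Davies, \emph{Some norm bounds and quadratic form inequalities for Schr\"odinger operators. II}, J. Operator Theory \textbf{12} (1984), 177--196.

\bibitem{FLS} R. L. Frank, A. Laptev and D. Suragan, \emph{Eigenvalue lower bounds through a generalized inradius}, arXiv:2509.18878.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{HNOR} R. Hindov, S. Nitzan, J.-F. Olsen and E. Rydhe, \emph{A sharp higher order Sobolev embedding}, Mathematika \textbf{71} (2025).

\bibitem{LaSi} H. B. Lawson and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. (2) \textbf{98} (1973), 427--450.

\bibitem{LeSo} E. Lenzmann and J. Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, Int. Math. Res. Not. IMRN (2021), 15040--15081.

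\bibitem{Le} R. Leylekian, \emph{Existence of an optimal shape for the first eigenvalue of polyharmonic operators}, arXiv:2402.11713.

\bibitem{Lieb} E. H. Lieb, \emph{On the lowest eigenvalue of the Laplacian for the intersection of two domains}, Invent. Math. \textbf{74} (1983), 441--448.

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case. I, II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 109--145 and 223--283.

\bibitem{Lo} O. Lopes, \emph{Radial symmetry of minimizers for some translation and rotation invariant functionals}, J. Differential Equations \textbf{124} (1996), 378--388.

\bibitem{Ma} M. Mari\c s, \emph{On the symmetry of minimizers}, Arch. Ration. Mech. Anal. \textbf{192} (2009), 311--330.

\bibitem{Na} N. S. Nadirashvili, \emph{Rayleigh's conjecture on the principal frequency of the clamped plate}, Arch. Rational Mech. Anal. \textbf{129} (1995), 1--10.

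\bibitem{Ow} M. P. Owen, \emph{The Hardy--Rellich inequality for polyharmonic operators}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{129} (1999), 825--839.

\bibitem{Su} D. Suragan, \emph{Rayleigh's conjecture in dimensions four and five}, arXiv:2611.11250.

\bibitem{Ta} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{3} (1976), 697--718.

\bibitem{Xin} Y. L. Xin, \emph{Some results on stable harmonic maps}, Duke Math. J. \textbf{47} (1980), 609--613.

\end{thebibliography}

\end{document}
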